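\documentclass[a4paper,11pt,leqno]{article}
\usepackage[T1]{fontenc}
\usepackage[margin=2.7cm]{geometry}
\usepackage{amsmath,amsthm,amssymb}

\theoremstyle{definition}
\newtheorem{defin}{Definition}[section]
\newtheorem{rem}[defin]{Remark}
\theoremstyle{plain}
\newtheorem{theo}[defin]{Theorem}
\newtheorem{prop}[defin]{Proposition}
\newtheorem{coroll}[defin]{Corollary}
\newtheorem{lemma}[defin]{Lemma}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\mc}{\mathcal}
\newcommand{\veps}{\varepsilon}
\newcommand{\vphi}{\varphi}
\newcommand{\g}{\gamma}
\newcommand{\p}{\partial}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\II}{\mathrm{II}}
\newcommand{\Id}{\mathrm{Id}}
\newcommand{\lap}{\lessapprox}

\title{\large\bfseries LOCAL ISOMETRIC EMBEDDING OF NEGATIVELY CURVED SURFACES\\ WITH NON-LIPSCHITZ CURVATURE}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
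\maketitle

\subsubsection*{Abstract}
{\small We prove that every two-dimensional Riemannian metric of class $W^{3,p}$, $p>2$, with negative Gauss curvature has local isometric embeddings of class $C^2$ in $\R^3$. This is false for $p=2$, even if the metric is also $C^2$. The existence theorem needs only a bound on the second differences of the curvature, and it covers log-Lipschitz and log-Zygmund curvatures, which can be nowhere differentiable. The same results hold for the hyperbolic Monge--Amp\`ere equation. The surface is constructed from two random asymptotic curves, by means of estimates whose gain of regularity decreases along the evolution.}

\subsubsection*{Mathematics Subject Classification (2020)}
{\small Primary: 53A05; Secondary: 35L70, 35R05, 35R60, 53C42}

\subsubsection*{Keywords}
{\small Isometric embedding, negative curvature, hyperbolic Monge--Amp\`ere equation, Zygmund regularity, random Goursat data}

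\section{Introduction}

Let $g$ be a Riemannian metric of class $C^2$ near the origin of $\R^2$, and let $K$ be its Gauss curvature. We look for a $C^2$ map $\mathbf r$, from a neighbourhood of the origin to $\R^3$, such that
\begin{equation}\label{eq:iso}
\p_i\mathbf r\cdot\p_j\mathbf r=g_{ij}\qquad(i,j=1,2),
\end{equation}
under the assumption $K<0$. The model for this problem is the hyperbolic Monge--Amp\`ere equation
\begin{equation}\label{eq:MA}
\det D^2z=f(x),\qquad f<0 .
\end{equation}
Both equations make sense as soon as $K$ and $f$ are continuous. The question is how much more regularity is needed to solve them.

For positive curvature the problem is elliptic, and by Schauder theory a metric of class $C^{2,\alpha}$ is enough. For negative curvature the classical tool is the method of characteristics: see Hartman and Wintner \cite{HW51,HW52}, Poznyak \cite{Poz} and the book of Han and Hong \cite{HH}. The characteristics are the two families of asymptotic curves. Along a curve of one family, the direction of the other family solves an ordinary differential equation which contains a \emph{transversal} derivative of $K$. For this reason the classical theory requires at least that $\nabla K$ be bounded. The difficulty is already visible for $f=-k(x_2)^2$: the solution $z=x_1\int_0^{x_2}k$ of \eqref{eq:MA} is of class $C^2$ only when $k$ is of class $C^1$.

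Later work lowered the regularity of the solution. Chen, Slemrod and Wang \cite{CSW} obtained $C^{1,1}$ immersions for particular families of metrics by compensated compactness; see also \cite{CHW,CS}. Recently Li \cite{Li} constructed $W^{2,p}$ immersions of large rectangles for metrics $E(x,y)\,dx^2+G(y)\,dy^2$ of class $W^{3,\infty}$ satisfying a monotonicity condition. Convex integration gives $C^1$ solutions of \eqref{eq:iso} for every continuous metric \cite{Nash,Kui}, and very weak solutions of \eqref{eq:MA} \cite{LP,CHI}, but no control on second derivatives. The counterexamples to local solvability in \cite{Pog,Kh} concern points where the curvature vanishes. As far as we know, apart from metrics with a special structure, no existence theorem for $C^2$ solutions was available when $K<0$ and $\nabla K$ is unbounded.

More is known for linear wave equations. Colombini, De Giorgi and Spagnolo \cite{CDS} showed that time-dependent log-Lipschitz coefficients cause only a finite loss of derivatives. Colombini and Lerner \cite{CL} allowed dependence on the space variables, using dyadic weights whose exponent decreases linearly in time. Tarama \cite{Tar} replaced first differences by second differences, and Colombini, Del Santo, Fanelli and M\'etivier \cite{CDFM} treated coefficients which are log-Zygmund in time and log-Lipschitz in space. Estimates of this kind do not suffice for \eqref{eq:iso}: the second fundamental form has to stay bounded, so there is no regularity available to lose.

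In this paper we solve \eqref{eq:iso} and \eqref{eq:MA} when $K$ and $f$ belong to $W^{1,p}$ for some $p>2$, or to the corresponding integral Zygmund class, or to the log-Zygmund class. We also show that the condition $p>2$ is optimal.

The proof uses the fact that no initial data are prescribed. We choose two initial asymptotic curves of class $C^{1,\veps}$ which oscillate randomly at all scales. Every other asymptotic curve inherits these oscillations, and so the integral of $\nabla K$ along it gains a small amount of regularity. The curves depend on $K$, and this produces one resonant term which is as large as the quantity being estimated. We absorb it by letting the gain decrease linearly along the evolution, as in \cite{CL,CDFM}.

Averaging along irregular curves is due to Davie \cite{Dav} and to Catellier and Gubinelli \cite{CG}. Gerencs\'er \cite{Ger} considered differentiable noise, and the splitting into a conditional mean and a martingale is the basis of L\^e's work \cite{Le}. The closest result is that of Bechtold, Harang and Rana \cite{BHR}, who regularize a semilinear wave equation through rough Goursat data. Their nonlinearity contains no derivatives of the unknown. In our problem it does, the data have to be $C^1$, and the noise is distorted as it propagates.

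\medskip
Section \ref{s:results} contains the statements, and Section \ref{s:tools} collects some facts from Fourier analysis and surface theory. The existence theorems are proved in Section \ref{s:proof}, and the counterexample is constructed in Section \ref{s:counter}.

\section{Basic definitions and main results}\label{s:results}

We write $\delta^2_yf(x)=f(x+y)+f(x-y)-2f(x)$.

\begin{defin}\label{d:Z}
Let $f$ be continuous in an open set $\Omega\subset\R^2$, and let $p<\infty$. We say that $f\in Z^p(\Omega)$ if, for every compact $\Omega'\subset\Omega$, there is a constant $C$ such that, for all small $y$,
\begin{equation}\label{h:Zp}
\|\delta_y^2f\|_{L^p(\Omega')}\le C\,|y| .
\end{equation}
We say that $f$ is \emph{log-Zygmund} if instead
\begin{equation}\label{h:LZ}
\|\delta_y^2f\|_{L^\infty(\Omega')}\le C\,|y|\log\left(1+\frac1{|y|}\right).
\end{equation}
\end{defin}

For $p>2$ the class $Z^p$ contains $W^{1,p}_{\rm loc}$. The log-Zygmund class contains the log-Lipschitz functions. Both contain nowhere differentiable functions of Weierstrass type.

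\begin{theo}\label{t:iso}
Let $g$ be a $C^2$ metric on $\Omega$ with Gauss curvature $K<0$. Suppose that $K\in Z^p(\Omega)$ for some $p>2$, or that $K$ is log-Zygmund. Then every point of $\Omega$ has a neighbourhood which admits an isometric embedding of class $C^{2,\veps}$ in $\R^3$. The exponent $\veps>0$ depends only on $p$ in the first case, and it is universal in the second.
\end{theo}

\begin{theo}\label{t:MA}
Let $f<0$ belong to $Z^p(\Omega)$ for some $p>2$, or be log-Zygmund. Then \eqref{eq:MA} has a solution of class $C^{2,\veps}$ near every point of $\Omega$.
\end{theo}

The restriction on $p$ cannot be removed.

\begin{theo}\label{t:counter}
Near the origin of $\R^2$ there exist
\begin{itemize}
\item[(i)] a metric of class $C^2\cap W^{3,2}$ with negative curvature, such that no neighbourhood of the origin has a $C^2$ isometric immersion in $\R^3$;
\item[(ii)] a negative function $f\in C^0\cap W^{1,2}$, such that \eqref{eq:MA} has no $C^2$ solution in any neighbourhood of the origin.
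\end{itemize}
\end{theo}

If $g\in W^{3,p}_{\rm loc}$ with $p>2$, then $g\in C^2$ and $K\in W^{1,p}_{\rm loc}$. Hence the threshold in this scale of spaces is determined.

\begin{coroll}
Let $1\le p\le\infty$. All negatively curved metrics of class $C^2\cap W^{3,p}_{\rm loc}$ have local $C^2$ isometric embeddings in $\R^3$ if and only if $p>2$.
\end{coroll}

\section{Tools}\label{s:tools}

\subsection{Dyadic decomposition and majorants}

We use a standard Littlewood--Paley decomposition with radial symbols, and we set $S_m=\Delta_0+\dots+\Delta_m$. The spectrum of $\Delta_0f$ lies in $\{|\zeta|\le2\}$. For $m\ge1$, that of $\Delta_mf$ lies in $\{2^{m-1}\le|\zeta|\le2^{m+1}\}$. The word \emph{periodic} refers to the lattice $2\pi\Z^2$, and norms of periodic functions are taken on a period cell.

Fix a function $\vphi$ with integral $1$, with spectrum in $\{|\zeta|\le1/2\}$, and comparable to $(1+|x|)^{-4}$. One can take the convolution of $(1+|x|)^{-4}$ with a suitable nonnegative Schwartz function. Set $\vphi_l(x)=4^l\vphi(2^lx)$.

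\begin{lemma}\label{l:maj}
For $0\le l\le j$ one has
$$
\vphi_l(x+y)\le C(1+2^l|y|)^4\vphi_l(x),\qquad \vphi_j\le C\,4^{j-l}\vphi_l,\qquad \vphi_j*\vphi_l\le C\vphi_l .
$$
If $\psi$ is bounded, then $|\Delta_j\psi|\le C\,|\psi|*\vphi_j$. If moreover its spectrum lies in $\{|\zeta|\le2^{j+1}\}$, then $|\p^\nu\psi|\le C_\nu2^{j|\nu|}\,|\psi|*\vphi_j$.
\end{lemma}

\begin{proof}
The first two inequalities are immediate. For the third, use $\vphi_l\le C4^l$ if $|x|\le2^{-l}$, and otherwise split the convolution integral at $|y|=|x|/2$. The last two assertions hold because every Schwartz function is bounded by a multiple of $\vphi$.
\end{proof}

\subsection{On functions of Zygmund type}

From now on $p>2$ is fixed, and in the log-Zygmund case we take $p=4$. We set
$$
s=1-\frac2p\in\,]0,1[\,.
$$

\begin{lemma}\label{l:a}
Let $K<0$ be of class $Z^p$ or log-Zygmund near the origin. There is a periodic function $a$, equal to $(K/K(0))^{1/4}$ near the origin, such that $1/2\le S_ma\le2$ for all $m\geq0$ and, in the two cases respectively,
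\begin{align}
\|\Delta_ma\|_{L^p}&\le C_0\,2^{-m},\label{a:p}\\
\|\Delta_ma\|_{L^\infty}&\le C_0\,(m+1)\,2^{-m}.\label{a:inf}
\end{align}
\end{lemma}

\begin{proof}
For $m\ge1$ the kernel $k_m$ of $\Delta_m$ is even and has integral zero, so $\Delta_mf=\frac12\int k_m(y)\,\delta_y^2f\,dy$. Hence, for bounded periodic functions, \eqref{h:Zp} implies \eqref{a:p} and \eqref{h:LZ} implies \eqref{a:inf}. (For the log-Zygmund class this is the argument of \cite[Section 3.3]{CDFM}.)

Multiply $K/K(0)-1$ by a cut-off function with small support, add $1$, and extend periodically. The resulting function $\widetilde K$ satisfies \eqref{h:Zp} or \eqref{h:LZ}, since the cut-off only adds $O(|y|)$ to the second differences. It is uniformly as close to $1$ as we wish. By the dyadic bounds and Bernstein's inequality, its first differences are $O(|y|^{1-s/2})$ in $L^p$ and $O(|y|^{s/2})$ in $L^\infty$ in the first case, and $O(|y|^{1/2})$ in $L^\infty$ in the second.

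Set $a=\widetilde K^{1/4}$. By Taylor's formula, $|\delta_y^2a|$ is controlled by $|\delta^2_y\widetilde K|$ and the squares of the first differences of $\widetilde K$. So $a$ satisfies \eqref{h:Zp} or \eqref{h:LZ} too. Finally, $\|S_ma-1\|_{L^\infty}\le C\|a-1\|_{L^\infty}$.
\end{proof}

\subsection{Line integrals and averages}

For a scalar function $\psi$ and a curve $Y:I\to\R^2$, the notation $\int_I\psi(Y)\,dY$ stands for the vector $\int_I\psi(Y(t))\dot Y(t)\,dt$.

\begin{lemma}\label{l:stokes}
Let $Y_0,Y_1:I\to\R^2$ be curves with speed at most $v_*$, contained in a convex set $\mc O$. Then, for $\psi\in C^1$,
$$
\left|\int_I\psi(Y_1)\,dY_1-\int_I\psi(Y_0)\,dY_0\right|\le2\sup_I|Y_1-Y_0|\,\Bigl(v_*|I|\sup_{\mc O}|\nabla\psi|+\sup_{\mc O}|\psi|\Bigr).
$$
\end{lemma}

\begin{proof}
Let $R=Y_1-Y_0$ and $Y_t=Y_0+tR$. The derivative of $\int\psi(Y_t)\,dY_t$ with respect to $t$ is $\int(\nabla\psi(Y_t)\cdot R)\,dY_t+\int\psi(Y_t)\,dR$. Integrate the last term by parts.
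\end{proof}

\begin{lemma}\label{l:osc}
Let $\chi\in C_0^\infty(\R^2)$, and let $H$ be bounded with spectrum in $\{|\zeta|\ge R\}$. For all $N$, $y$ and $\sigma>0$,
$$
\left|\int H(y+\sigma\omega)\chi(\omega)\,d\omega\right|\le C_N(\sigma R)^{-N}\|H\|_{L^\infty}.
$$
\end{lemma}

\begin{proof}
The integral does not change if we remove from $\chi$, by a smooth cut-off, its frequencies below $\sigma R/2$. What is left has $L^1$ norm $O((\sigma R)^{-N})$.
\end{proof}

We will use the Azuma--Hoeffding inequality in the following form. Let $(\mu_k)$ be real martingale differences with $|\mu_k|\le d_k$, where the $d_k$ are predictable and $\sum d_k^2\le d^2$ for a deterministic $d$. Then
\begin{equation}\label{eq:azuma}
\mathbb P\Bigl(\Bigl|\sum\mu_k\Bigr|>t\Bigr)\le2\exp\bigl(-t^2/(2d^2)\bigr).
\end{equation}

\subsection{The Gauss--Codazzi equations}

The fundamental theorem of surface theory holds in the class $C^2$ \cite{HW50}; see also \cite{Mar}.

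\begin{prop}\label{p:bonnet}
Let $g$ be a $C^2$ metric on a disc, with Christoffel symbols $\Gamma$, and let $\II$ be a continuous symmetric $2$-tensor. Then $\II$ is the second fundamental form of a $C^2$ isometric immersion if and only if, in the sense of distributions,
\begin{equation}\label{eq:GC}
\det\II=K\det g,\qquad \p_1\II_{i2}-\p_2\II_{i1}=\sum_l\left(\Gamma^l_{i1}\II_{l2}-\Gamma^l_{i2}\II_{l1}\right)\quad(i=1,2).
\end{equation}
\end{prop}

If $\II\in C^{0,\veps}$, the formula $\p_i\p_j\mathbf r=\sum_l\Gamma^l_{ij}\p_l\mathbf r+\II_{ij}\mathbf n$, where $\mathbf n$ is the unit normal, shows that the immersion is $C^{2,\veps}$.

\section{Proof of the existence theorems}\label{s:proof}

\subsection{Asymptotic coordinates}

We take as unknown the map $X(u,v)\in\R^2$ whose coordinate lines will be the asymptotic curves. The equation for it has the form
\begin{equation}\label{eq:X}
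\p_u\bigl(a(X)^2X_v\bigr)+\p_v\bigl(a(X)^2X_u\bigr)=2\,a(X)^2\,Q(X)(X_u,X_v).
\end{equation}

\begin{prop}\label{p:main}
Let $a$ be periodic, with $1/2\le S_ma\le2$ for all $m$, and assume \eqref{a:p} or \eqref{a:inf}. Let $Q$ be a bounded Lipschitz function on $\R^2$, with values in the symmetric bilinear maps $\R^2\times\R^2\to\R^2$. There are $\veps=\veps(p)>0$ and $T_0>0$ such that, for all $T\le T_0$ and $x_*\in\R^2$, equation \eqref{eq:X} has a distributional solution $X\in C^{1,\veps}([0,T]^2)$ with $X(0,0)=x_*$ and
\begin{equation}\label{c:1}
|X_u-e_1|\le1/10,\qquad|X_v-e_2|\le1/10 .
\end{equation}
\end{prop}

Let us deduce Theorems \ref{t:iso} and \ref{t:MA} from it. We may work at the origin. Take $a$ from Lemma \ref{l:a}, $Q=-\Gamma$ near the origin, $T$ small and $x_*=(-T/2,-T/2)$. By \eqref{c:1} and the contraction principle, $X$ is a $C^{1,\veps}$ diffeomorphism onto a set containing the disc $\{|x|\le T/4\}$. Define a field of endomorphisms $\Sigma$ and a $2$-tensor $\II$, both of class $C^{0,\veps}$, by
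$$
\Sigma X_u=\sqrt{-K}\,X_u,\qquad\Sigma X_v=-\sqrt{-K}\,X_v,\qquad\II(Y,Y')=\mathrm{vol}_g(\Sigma Y,Y').
$$
Since $\operatorname{tr}\Sigma=0$ and $\det\Sigma=K$, the tensor $\II$ is symmetric and satisfies the Gauss equation.

The area form is parallel, so the Codazzi equations are equivalent to $d\Sigma^i+\sum_{j,l}\Gamma^i_{jl}\,dx^j\wedge\Sigma^l=0$, where $\Sigma$ is viewed as a vector-valued $1$-form. This weak identity between continuous forms is invariant under $C^1$ changes of variables. In the variables $(u,v)$ we have $\Sigma=\sqrt{-K}\,(X_u\,du-X_v\,dv)$, and the identity is exactly \eqref{eq:X}. Proposition \ref{p:bonnet} now gives an immersion, which is an embedding on a smaller disc.

For Theorem \ref{t:MA}, replace $K$ by $f$, $\Gamma$ by $0$ and $\mathrm{vol}_g$ by the Euclidean area form. Then $\II$ is a symmetric matrix with determinant $f$ and curl-free rows. Hence $\II=D^2z$ with $z\in C^{2,\veps}$.

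The rest of the section proves Proposition \ref{p:main}.

\subsection{Random data and approximate solutions}

We replace $a$ by $S_Ja$, still denoted by $a$, and prove estimates independent of $J$. Here $a_m$ denotes the block $\Delta_m$ of the original function for $m\le J$, and $a_m=0$ for $m>J$. We put
$$
a_{\le m}=a_0+\dots+a_m,\qquad G_m=2^m|a_m|,\qquad G_{m,l}=G_m*\vphi_l .
$$
Bernstein's inequality and Lemma \ref{l:maj} give, in both cases,
\begin{equation}\label{eq:G}
\|G_m\|_{L^p}\le C(m+1),\quad\|G_m\|_{L^\infty}\le C(m+1)2^{2m/p},\quad|\p^\nu a_m|\le C_\nu2^{m(|\nu|-1)}G_{m,m}.
\end{equation}
As $a$ is now smooth, \eqref{eq:X} can be written
\begin{equation}\label{eq:V}
\p_u\bigl(a(X)X_v\bigr)=-\bigl(\nabla a(X)\cdot X_v\bigr)X_u+a(X)\,Q(X)(X_u,X_v),
\end{equation}
or in the same way with $u$ and $v$ exchanged. Every statement below has a symmetric counterpart, which we use without further comment.

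Set $\g=s/40$. The number $\veps>0$, much smaller than $\g^2$, will be fixed in Subsection \ref{ss:strip} in terms of $p$ only. Let $\omega_{n,k}$ and $\omega'_{n,k}$ be independent random vectors in $\R^2$, with a common smooth density $\chi$ supported in the unit disc. Take $\phi\in C_0^\infty(]0,3[)$ with $\phi=1$ on $[1,2]$. We prescribe
\begin{equation}\label{eq:data}
\begin{aligned}
X(0,v)&=x_*+ve_2+\sum_{n\ge n_0}\sum_{k\ge0}2^{-(1+\veps)n}\,\omega_{n,k}\,\phi(2^nv-k),\\
X(u,0)&=x_*+ue_1+\sum_{n\ge n_0}\sum_{k\ge0}2^{-(1+\veps)n}\,\omega'_{n,k}\,\phi(2^nu-k).
\end{aligned}
\end{equation}
The two series are bounded in $C^{1,\veps}$, uniformly in the random variables. We fix $n_0$ so that their derivatives are bounded by $1/20$.

Equation \eqref{eq:V} has the form $X_{uv}=\mc N(X,X_u,X_v)$. Replace the last two arguments by their projections on the disc of radius $2$. The right-hand side becomes globally Lipschitz, and Picard iteration gives a unique $C^1$ solution on $[0,T]^2$ with data \eqref{eq:data} and with $X_{uv}$ continuous. It depends continuously on the data. The values of $X$, $X_u$, $X_v$ at $(u,v)$ depend only on the data and their derivatives on $[0,u]$ and $[0,v]$. Where \eqref{c:1} holds, the projection is inactive.

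We now describe the estimates to be propagated. They involve constants $\Lambda$, $\eta$, $\beta$, to be chosen later, and the decreasing exponent
$$
\theta(t)=\g+\frac{\g^2}4-\beta t .
$$
We always assume
\begin{equation}\label{eq:standing}
\eta\le1,\qquad T\le1/2,\qquad\Lambda T\le1,\qquad8\beta T\le\g^2,
\end{equation}
so that $\theta\ge\g$ on $[0,2T]$. The notation $A\lesssim B$ means $A\le CB$, where $C$ depends only on $C_0$, $p$ and $Q$. In particular $C$ does not depend on $J$, $x_*$, $\Lambda$, $\eta$, $\beta$ or $T$.

By a \emph{segment} we mean a horizontal or vertical one. We denote by $t_I$ the maximum of $u+v$ on a segment $I$. An integral over $I$ with no differential is taken with respect to length. For Lipschitz functions $w:I\to\R$ and $\xi:I\to\R^2$, with total variations $\Var w$ and $\Var\xi$, we set
$$
\|w\|_m=\|w\|_{L^\infty}+2^{-2\g m}\Var w,
$$
and we call $\xi$ \emph{$m$-admissible} if $\Var\xi\le2^{-(1-2\g)m}$. Admissibility is preserved when we add a constant to $\xi$, shorten $I$, or decrease $m$.

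\begin{defin}\label{d:control}
Let $D\subset[0,T]^2$ be a rectangle $[0,\bar u]\times[0,\bar v]$, or the set $D_\tau=\{(u,v)\in[0,T]^2:u+v\le\tau\}$. We say that $X$ is \emph{controlled on $D$} if \eqref{c:1} holds on $D$ and if, for all segments $I\subset D$, all $m\ge0$ and all $m$-admissible $\xi$,
\begin{align}
\int_IG_{m,l}(X+\xi)&\le\Lambda(m+1)|I|+\eta&&(0\le l\le m),\label{c:2}\\
\left|\int_Iw\,\psi(X+\xi)\,dX\right|&\le2^{-\theta(t_I)m}\,\|w\|_m&&(m\ge1).\label{c:3}
\end{align}
In \eqref{c:3}, $w$ is any Lipschitz function and $\psi$ is any of $2^ma_m$, $\p_1a_m$, $\p_2a_m$.
\end{defin}

Inequality \eqref{c:2} says that no characteristic stays for long where $\nabla a_m$ is large. Inequality \eqref{c:3} expresses the cancellations along the characteristics. All the conditions are closed under $C^1$ convergence, so they define measurable events.

\subsection{Transport along a characteristic}

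Fix $v$ and let $c(u)=X(u,v)$ for $0\le u\le\bar u$. We set $\alpha_m=a_{\le m}(c)$ and define matrices $A_m$, $M_m$, $L_m$, depending on $u$, by
\begin{gather*}
A_mY=-\alpha_m^{-1}\bigl(\nabla a_{\le m}(c)\cdot Y\bigr)\dot c+Q(c)(\dot c,Y),\\
\dot M_m=A_mM_m,\qquad M_m(0)=\Id,\qquad L_m=\frac{\alpha_m(0)}{\alpha_m}\,M_m .
\end{gather*}
By \eqref{eq:V}, we have $X_v(u,v)=L_m(u)X_v(0,v)$ when $m\ge J$.

\begin{lemma}\label{l:transport}
There is $T_1>0$, depending only on $C_0$, $p$, $Q$, with the following property. If $T\le T_1$ and $X$ is controlled on $[0,\bar u]\times[0,v]$, then for all $m\ge0$
\begin{gather}
|L_m-\Id|\le1/40,\qquad|\dot L_m|\lesssim(m+1)2^{2m/p},\label{tr:1}\\
\int_0^{\bar u}\bigl(|\nabla a_{\le m}(c)|+|A_m|+|\dot L_m|\bigr)du\lesssim(m+1)^2,\label{tr:2}\\
|X_v(u,v)-L_m(u)X_v(0,v)|\lesssim2^{-\g m}.\label{tr:3}
\end{gather}
\end{lemma}

\begin{proof}
The bounds for $\nabla a_{\le m}(c)$ and $A_m$ in \eqref{tr:2} follow from \eqref{eq:G} and \eqref{c:2}. Suppose that $|M_{m-1}-\Id|\le1/2$. We have
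$$
M_{m-1}^{-1}M_m-\Id=\int_0^uM_{m-1}^{-1}(A_m-A_{m-1})M_m\,du',
$$
where
$$
(A_m-A_{m-1})Y=-\alpha_m^{-1}\bigl(\nabla a_m(c)\cdot Y\bigr)\dot c-\bigl(\alpha_m^{-1}-\alpha_{m-1}^{-1}\bigr)\bigl(\nabla a_{\le m-1}(c)\cdot Y\bigr)\dot c .
$$
To the first term we apply \eqref{c:3}. The weights $w$ are products of $\alpha_m^{-1}$ with entries of $M_{m-1}^{-1}$ and $M_m$. Their variation is $\lesssim(m+1)^2\|M_m\|_{L^\infty}$, so $\|w\|_m\lesssim\|M_m\|_{L^\infty}$. The second term contributes $\lesssim(m+1)^32^{-sm}\|M_m\|_{L^\infty}$, by \eqref{eq:G}. Hence
$$
\|M_m-M_{m-1}\|_{L^\infty}\le C\,2^{-\g m}\|M_m\|_{L^\infty}.
$$

Choose $m_1$ with $3C\sum_{m>m_1}2^{-\g m}\le1/200$. For $m\le m_1$ the matrices $A_m$ are uniformly bounded, so $|M_m-\Id|\le1/200$ if $T_1$ is small. For $m>m_1$, induction gives $\|M_m\|_{L^\infty}\le3$ and then $|M_m-\Id|\le1/100$. Summing the differences, we get $|M_J-M_m|\lesssim2^{-\g m}$.

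Finally, \eqref{eq:G} gives $|\alpha_m-\alpha_m(0)|\lesssim T^{s/2}$, $|\alpha_J-\alpha_m|\lesssim2^{-\g m}$ and $\|\nabla a_{\le m}\|_{L^\infty}\lesssim(m+1)2^{2m/p}$. The remaining assertions follow.
\end{proof}

From now on $T\le T_1$.

\subsection{Expansion in a thin strip}\label{ss:strip}

To a large integer $j$ we attach the quantities
\begin{gather*}
n=\lfloor(1-2\veps)j\rfloor,\qquad h=2^{-n},\qquad\sigma=h^{1+\veps},\qquad l(j)=\lfloor(1+\veps)n\rfloor\le j,\\
j_-=\lfloor(1-2\g)j\rfloor,\qquad j_+=\lfloor(1+\g/2)j\rfloor,\qquad\delta=2^{-\g j_-},\qquad\varrho=2^{-\g j_+}.
\end{gather*}
The bumps of order $n$ in \eqref{eq:data} have length $3h$ and height $\sigma$. They move a curve across many wavelengths $2^{-j}$, because
\begin{equation}\label{eq:sigma}
2^j\sigma\ge2^{\veps j}.
\end{equation}

We write $A\lap B$, or $A=O^*(B)$, if $|A|\lesssim2^{c\veps j}B$ with a numerical constant $c$. Thus fixed powers of $j$, $2^jh$ and $2^{j-l(j)}$ are $\lap1$. This notation is used finitely many times, so we can fix $\veps=\veps(p)$ such that $c\veps\le\g^2/4$ each time. Since $\g=s/40$, we have
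\begin{equation}\label{eq:scales}
\delta^2+2^{j_-}h+2^{2j_+/p}h+2^{-sj_-}\lap\varrho\le\delta,\qquad2^{j_+}h\delta\lap2^{-\g j/4}.
\end{equation}
We consider only $j\ge j_0$, where $j_0$ is larger than a constant depending on $C_0$, $p$, $Q$. In particular $n\ge n_0$. Moreover, since $(1-2\g)j_+\le(1-\g)j$,
\begin{equation}\label{eq:adm}
\Var\xi\lap h\quad\Longrightarrow\quad\xi\text{ is $m$-admissible for all }m\le j_+ .
\end{equation}

Fix $\bar u$ and $v_0$. Along the curve $c=X(\cdot,v_0)$ we set $\alpha=\alpha_{j_-}$, $A=A_{j_-}$, $L=L_{j_-}$, $W=(\alpha L)^{-1}$ and $\bar L=L(\bar u)$. For $y\in\R^2$ define
\begin{equation}\label{eq:E}
F_m(y)=-\bar L\int_0^{\bar u}a_m(c+Ly)\,W\dot c\,du,\qquad E(y)=\sum_{j_-<m\le j_+}\bigl(F_m(y)-F_m(0)\bigr).
\end{equation}
These objects depend only on the curve $c$. The next lemma says that they predict the solution above $c$ from the increment of the data.

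\begin{lemma}\label{l:strip}
\begin{itemize}
\item[(i)] Let $X$ be controlled on $[0,\bar u]\times[0,v_0]$. For $|y|\le3h$ and $j_-<m\le j_+$,
\begin{equation}\label{st:F}
2^m|F_m(y)|+|DF_m(y)|\lesssim2^{-\theta(\bar u+v_0)m},\qquad|E(y)|\lesssim h\delta,\qquad|DE(y)|\lesssim\delta .
\end{equation}
\item[(ii)] Let $X$ be controlled on $[0,\bar u]\times[0,v_1]$, where $v_0\le v_1\le v_0+2h$. Then, with $y=X(0,v_1)-X(0,v_0)$,
\begin{align}
X_v(\bar u,v_1)&=\bar LX_v(0,v_1)+O^*(\delta),\label{st:V}\\
X(\bar u,v_1)&=X(\bar u,v_0)+\bar Ly+E(y)+O^*(h\varrho).\label{st:X}
\end{align}
\end{itemize}
\end{lemma}

\begin{proof}
The matrices $L$ and $W$ are bounded and have variation $\lesssim j^2$. By \eqref{eq:adm} the shift $Ly$ is admissible. So \eqref{c:3} gives the first bound in \eqref{st:F}, and the other two follow by summation and from $E(0)=0$. We prove (ii) in three steps, writing $b=a_{\le j_+}-a_{\le j_-}$.

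\smallskip
\emph{Step 1: freezing the low frequencies.} Let $v_0\le v\le v_1$. Apply \eqref{tr:1} and \eqref{tr:3} on vertical segments, with $m=j_+$. By \eqref{eq:scales},
\begin{equation}\label{st:U}
|X_u(u,v)-\dot c(u)|\lap\varrho .
\end{equation}
Put $V=X_v(\cdot,v)$. Let $\widetilde V=L_{j_+}V(0)$, where $L_{j_+}$ is now computed along $X(\cdot,v)$. Then $|V-\widetilde V|\lesssim\varrho$, $\Var\widetilde V\lesssim j^2$, and
$$
\p_u\bigl(a_{\le j_+}(X)\widetilde V\bigr)=-\bigl(\nabla a_{\le j_+}(X)\cdot\widetilde V\bigr)X_u+a_{\le j_+}(X)\,Q(X)(X_u,\widetilde V).
$$
We integrate this in $u$ and make the following substitutions, each with an error $O^*(\varrho)$.
\begin{itemize}
\item We replace $\widetilde V$ by $V$ and $X_u$ by $\dot c$, using \eqref{tr:2} and \eqref{st:U}.
\item We replace $Q(X)$ by $Q(c)$, and the undifferentiated factor $a_{\le j_+}(X)$ by $\alpha$. The differences are $\lap h+2^{-sj_-}+2^{2j_-/p}h$.
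\item We replace $\nabla a_{\le j_-}(X)$ by $\nabla a_{\le j_-}(c)$. For $m\le j_-$, Lemma \ref{l:maj} gives $|\nabla a_m(X)-\nabla a_m(c)|\lesssim2^mh\,G_{m,m}(c)$. By \eqref{c:2}, the total error is $\lap2^{j_-}h$.
\end{itemize}
The result is
$$
\alpha V=\alpha(0)V(0)+\int_0^uA\,\alpha V\,du'-\int_0^u\p_v\bigl(b(X)\bigr)\dot c\,du'+r,\qquad r=O^*(\varrho).
$$
We solve this by variation of constants. The contribution of $r$ to $\alpha V$ is $r+M\int_0^uM^{-1}Ar$, with $M=M_{j_-}$, and it is $O^*(\varrho)$ by \eqref{tr:2}. Therefore
\begin{equation}\label{st:duh}
V=LV(0)-L\int_0^u\p_v\bigl(b(X)\bigr)W\dot c\,du'+O^*(\varrho).
\end{equation}

\emph{Step 2: the first order term.} In the last integral $\p_v(b(X))=\nabla b(X)\cdot V$. Replace $V$ by $\widetilde V$ and $\dot c$ by $X_u$, at the cost $O^*(\varrho)$, and apply \eqref{c:3} on the horizontal segment at height $v$. The integral is then $\lap\varrho+\sum_{m>j_-}2^{-\g m}\lesssim\delta$. This proves \eqref{st:V}.

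Now integrate \eqref{st:duh} over $[v_0,v_1]$. With $c_1=X(\cdot,v_1)$, we find
\begin{equation}\label{st:e}
c_1=c+Ly+e+O^*(h\varrho),\qquad e(u)=-L(u)\int_0^u\bigl(b(c_1)-b(c)\bigr)W\dot c\,du' ,
\end{equation}
and $e=O^*(h\delta)$. By \eqref{tr:2},
$$
\int_0^{\bar u}|b(c_1)-b(c)|\,du\lesssim\int_{v_0}^{v_1}\!\!\int_0^{\bar u}|\nabla b(X)|\,du\,dv\lap h ,
$$
and hence $\Var e\lap h$.

\smallskip
\emph{Step 3: the second order term.} It remains to bound
$$
e(\bar u)-E(y)=-\bar L\int_0^{\bar u}\bigl(b(c_1)-b(c+Ly)\bigr)W\dot c\,du .
$$
By \eqref{st:e} and \eqref{eq:scales}, the points $c_1$ and $c+Ly+e$ are at distance $\lesssim2^{-j_+}$. So Lemma \ref{l:maj} gives
$$
|b(c_1)-b(c+Ly+e)|\lap h\varrho\sum_{m\le j_+}G_{m,m}(c_1),
$$
and the integral of the right-hand side is $O^*(h\varrho)$ by \eqref{c:2}. What is left is
$$
\sum_{j_-<m\le j_+}\int_0^1\!\!\int_0^{\bar u}\bigl(\nabla a_m(c+Ly+te)\cdot e\bigr)W\dot c\,du\,dt .
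$$
The shifts $Ly+te$ are admissible, by \eqref{eq:adm}. The weights, which are products of entries of $e$ and $W$, satisfy $\|w\|_m\lap h\delta+2^{-2\g m}h\lesssim h\delta$. By \eqref{c:3} the sum is $\lap h\delta^2\lap h\varrho$, and \eqref{st:X} follows.
\end{proof}

\subsection{Averaging along the characteristics}

Let $\mc P_j$ consist of the functions $2^ja_j$, $\p_1a_j$, $\p_2a_j$ and, in case \eqref{a:p} only, of the functions $\Delta_jG_m$ with $m+1\le2^j$. It has at most $2^j+3$ elements. Each $\psi\in\mc P_j$ is periodic, has spectrum in $\{2^{j-1}\le|\zeta|\le2^{j+1}\}$, and satisfies
\begin{equation}\label{eq:psi}
\|\psi\|_{L^p}\lap1,\qquad\|\psi\|_{L^\infty}\lap2^{2j/p}.
\end{equation}
We put $\psi^*=|\psi|*\vphi_j$ and $\psi^\sharp=|\psi|*\vphi_{l(j)}$. By Lemma \ref{l:maj}, if $|x-x'|\lesssim h$ and $|\nu|\le2$, then
\begin{equation}\label{eq:star}
2^{-j|\nu|}|\p^\nu\psi(x')|\lesssim\psi^*(x')\lap\psi^*(x)\lap\psi^\sharp(x).
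\end{equation}

In the next estimate it is essential that no factor $2^{c\veps j}$ is lost.

\begin{prop}\label{p:aver}
If $j_0$ is large enough, depending only on $C_0$, $p$, $Q$, there is a realization of the data \eqref{eq:data} with the following property. Whenever $X$ is controlled on $D_\tau$, one has
\begin{equation}\label{eq:key}
\left|\int_Iw\,\psi(X+\xi)\,dX\right|\lesssim\int_I2^{-\theta(u+v)j}\,\psi^\sharp(X+\xi)\;+\;2^{-sj/8}
\end{equation}
for all $j\ge j_0$, all $\psi\in\mc P_j$, all segments $I\subset D_\tau$, all $j$-admissible $\xi$ and all $w$ with $\|w\|_j\le1$.
\end{prop}

\begin{proof}
We describe the argument for vertical segments.

\smallskip
\emph{Step 1: choice of the data.} Fix $j$, $\psi$, $\bar u$ and a constant $\xi\in\R^2$. For $k\ge0$ with $(k+2)h\le T$, let $I_k=[(k+1)h,(k+2)h]$. Let $\mc G_k$ be the event that $X$ is controlled on $[0,\bar u]\times[0,kh]$; these events decrease with $k$. On $\mc G_k$, define $\bar L$ and $E$ by \eqref{eq:E} with $v_0=kh$, and set
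\begin{gather*}
x_k=X(\bar u,kh)+\xi,\qquad y_k(v)=X(0,v)-X(0,kh),\\
Y_k=x_k+\bar Ly_k+E(y_k),\qquad Z_k=\int_{I_k}\psi(Y_k)\,dY_k .
\end{gather*}
Outside $\mc G_k$ we put $Z_k=0$.

The objects $\mc G_k$, $x_k$, $\bar L$, $E$ do not depend on the variables $\omega_{n,k'}$ with $k'\ge k$. On $I_k$ we have $|y_k|\le3h$ and
$$
y_k(v)=y_k^0(v)+\sigma\,\omega_{n,k},
$$
where $y_k^0$ depends neither on $\omega_{n,k}$ nor on the $\omega_{n,k'}$ with $k'\ge k+2$. Let $\bar Z_k$ be the mean of $Z_k$ with respect to $\omega_{n,k}$ alone. Fix a parity, and condition on all variables except the $\omega_{n,k}$ with $k$ of that parity. Then, for these $k$, the vectors $Z_k-\bar Z_k$ are martingale differences.

By \eqref{st:F}, the curve $Y_k$ has bounded speed and stays at distance $\lesssim h$ from $x_k$. So \eqref{eq:star} gives the predictable bound
$$
|Z_k-\bar Z_k|\lap h\,\psi^*(x_k)\,\mathbf 1_{\mc G_k}.
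$$
By \eqref{c:1}, the points $x_k$ for which $\mc G_k$ holds are the centres of disjoint discs of radius $2^{-j}/3$, which lie in one period cell. On each disc $\psi^*$ is comparable to its value at the centre. Hence $\sum_k\psi^*(x_k)^p\mathbf 1_{\mc G_k}\lesssim4^j\|\psi\|_{L^p}^p$. There are at most $1/h$ indices $k$, so H\"older's inequality yields the deterministic bound
$$
\sum_kh^2\psi^*(x_k)^2\,\mathbf 1_{\mc G_k}\lap h^2\,h^{-(1-2/p)}\,2^{4j/p}\lap2^{-sj}.
$$
This is small because $p>2$. We apply \eqref{eq:azuma} to each component and each parity. For given $k_1\le k_2$, we obtain
\begin{equation}\label{eq:mart}
\Bigl|\sum_{k=k_1}^{k_2}(Z_k-\bar Z_k)\Bigr|\le2^{-sj/4}
\end{equation}
outside an event of probability at most $8\exp(-2^{sj/4})$.

Let $\bar u$ range over $2^{-4j}\Z\cap[0,T]$, and $\xi$ over the points of $2^{-4j}\Z^2$ in a period cell. There are at most $C2^{15j}$ choices of $(\psi,\bar u,\xi,k_1,k_2)$. If $j_0$ is large, then with positive probability \eqref{eq:mart} holds for all these choices, for all $j\ge j_0$, and in both coordinate directions. We fix such a realization.

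\smallskip
\emph{Step 2: the mean.} Suppose that $X$ is controlled on $D_\tau$ and that $\{\bar u\}\times I_k\subset D_\tau$. Then $\mc G_k$ holds. We set
$$
R_k=\int_{I_k}2^{-\theta(\bar u+v)j}\,\psi^\sharp\bigl(X(\bar u,v)+\xi\bigr)\,dv .
$$
The choice of $\veps$ ensures that $2^{c\veps j}\varrho\lesssim2^{-\theta(0)j}$. Together with \eqref{eq:star}, this shows that
\begin{equation}\label{eq:neg}
\text{every quantity }O^*\bigl(h\varrho\,\psi^*(x_k)\bigr)\text{ is }\lesssim R_k .
\end{equation}
In particular, \eqref{st:X} and Lemma \ref{l:stokes} give
\begin{equation}\label{eq:block}
\left|\int_{\{\bar u\}\times I_k}\psi(X+\xi)\,dX-Z_k\right|\lesssim R_k .
\end{equation}
We claim that also
\begin{equation}\label{eq:mean}
|\bar Z_k|\lesssim R_k+h\,2^{-j}.
\end{equation}

The derivative $\dot y_k$ does not depend on $\omega_{n,k}$ on $I_k$. Writing $y=y_k^0(v)+\sigma\omega$, we therefore have
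$$
\bar Z_k=\int_{I_k}\left(\int\psi\bigl(x_k+\bar Ly+E(y)\bigr)\bigl(\bar L+DE(y)\bigr)\chi(\omega)\,d\omega\right)\dot y_k(v)\,dv .
$$
By Taylor's formula, \eqref{st:F} and \eqref{eq:star}, the matrix integrated against $\chi$ equals
$$
\psi\,\bar L+(\nabla\psi\cdot E)\,\bar L+\psi\,DE+O^*\bigl(\delta^2\psi^*(x_k)\bigr),
$$
where $\psi$ and $\nabla\psi$ are evaluated at $x_k+\bar Ly$. The remainder is covered by \eqref{eq:neg}.

We insert the sum \eqref{eq:E}. By \eqref{tr:1}, the spectrum of $F_m$ lies in $\{2^{m-2}\le|\zeta|\le2^{m+2}\}$, and that of $y\mapsto\psi(x_k+\bar Ly)$ lies in $\{2^{j-2}\le|\zeta|\le2^{j+2}\}$. Consider the term $\psi\bar L$, the terms containing a constant $F_m(0)$, and the terms containing $F_m$ or $DF_m$ with $|m-j|\ge6$. Each of them has spectrum in $\{|\zeta|\ge2^{j-3}\}$ and is bounded on $\R^2$ by a fixed power of $2^j$. By Lemma \ref{l:osc} and \eqref{eq:sigma}, their total contribution is $\lesssim h2^{-j}$.

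There remain the resonant terms $(\nabla\psi\cdot F_m)\bar L+\psi\,DF_m$ with $|m-j|\le5$. By \eqref{st:F}, their integral against $\chi$ is
$$
\lesssim2^{-\theta(\bar u+kh)j}\int\psi^*(x_k+\bar Ly)\,\chi(\omega)\,d\omega .
$$
By \eqref{st:X} and \eqref{st:F}, the point $x_k+\bar Ly$ is at distance $\lesssim\sigma+O^*(h\delta)\lesssim\sigma$ from $X(\bar u,v)+\xi$. Since $\sigma$ is comparable to $2^{-l(j)}$, the last integral is
$$
\lesssim(\psi^**\vphi_{l(j)})\bigl(X(\bar u,v)+\xi\bigr)\lesssim\psi^\sharp\bigl(X(\bar u,v)+\xi\bigr).
$$
As $\theta$ is decreasing, \eqref{eq:mean} follows.

\smallskip
\emph{Step 3: constant shifts.} Let $I\subset D_\tau$ be a vertical segment with abscissa $\bar u$, and suppose first that $\bar u$ and $\xi$ lie on the grids of Step 1. The blocks $I_k$ contained in $I$ cover it up to a set of length at most $3h$. By \eqref{eq:psi}, this set contributes $O^*(2^{-sj})$. So \eqref{eq:mart}, \eqref{eq:block} and \eqref{eq:mean} give
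\begin{equation}\label{eq:key0}
\left|\int_I\psi(X+\xi)\,dX\right|\lesssim\int_I2^{-\theta(u+v)j}\,\psi^\sharp(X+\xi)\;+\;2^{-sj/4}.
\end{equation}
In general, round $\bar u$ down to the grid, which keeps the segment in $D_\tau$, and round $\xi$ modulo the periods. By Lemma \ref{l:stokes} the left-hand side changes by $O^*(2^{-2j})$, while $\psi^\sharp$ changes by a bounded factor. Thus \eqref{eq:key0} holds for all $I$ and all constant $\xi$.

\smallskip
\emph{Step 4: variable weights and shifts.} Divide $I$ into $\lesssim2^{sj/8}$ segments, on each of which $w$ and $2^j\xi$ have variation at most $2^{(2\g-s/8)j}=2^{-3\g j}$. On each of them replace $w$ and $\xi$ by one of their values. By \eqref{eq:star}, the total error is $\lap2^{-3\g j}\int_I\psi^\sharp(X+\xi)$, which is allowed in \eqref{eq:key}. Applying \eqref{eq:key0} to each piece and summing, we obtain \eqref{eq:key}.
\end{proof}

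\subsection{Final estimate}

We choose $\Lambda$, then $\eta$ and $\beta$, then $j_0$, and finally $T$. We take the data given by Proposition \ref{p:aver}, assume that $X$ is controlled on $D_\tau$, and improve each of the three conditions.

First, by \eqref{tr:1},
\begin{equation}\label{imp:1}
|X_v-e_2|\le\frac1{20}+\frac1{40}\cdot\frac{21}{20}<\frac1{10},
\end{equation}
and the same holds for $X_u-e_1$.

Next we consider \eqref{c:2}. In case \eqref{a:inf} we take $\Lambda=2C_0$, and \eqref{c:2} holds with a factor $1/2$ on the right. In case \eqref{a:p}, let $i_1=\max\{j_0,\lceil\log_2(m+1)\rceil\}$. In view of the spectrum of $\vphi_l$,
$$
G_{m,l}=(S_{i_1}G_m)*\vphi_l+\sum_{i_1<i\le l}(\Delta_iG_m)*\vphi_l .
$$
Since $\|G_m\|_{L^p}\le C_0$, the first term is $\lesssim2^{i_1}\le2^{j_0}+2(m+1)$, by Bernstein's inequality. Each of the other terms is an average of translates of $\psi=\Delta_iG_m\in\mc P_i$. For this function $\psi^\sharp\lesssim G_{m,l(i)}$, and $l(i)\le m$. We may therefore apply \eqref{eq:key} and then \eqref{c:2}. By \eqref{c:1}, the integral of a nonnegative function with respect to length is at most $10/9$ times the norm of its integral with respect to $dX$. We obtain
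$$
\int_IG_{m,l}(X+\xi)\le C_1(m+1)|I|+C_12^{j_0}T+C_12^{-\g j_0}\bigl(\Lambda(m+1)|I|+1\bigr),
$$
where $C_1$ depends only on $C_0$, $p$, $Q$. We take $\Lambda=4C_1$. Then \eqref{c:2} holds with a factor $1/2$, provided that
\begin{equation}\label{imp:2}
C_12^{-\g j_0}\le\eta/4,\qquad C_12^{j_0}T\le\eta/4 .
\end{equation}

Finally we consider \eqref{c:3}, with $m=j$ and $\|w\|_j\le1$. Let $j\ge j_0$. For the functions $\psi$ in \eqref{c:3} we have $\psi^\sharp\lesssim G_{j,l(j)}$. Starting from the endpoint where $u+v=t_I$, cut $I$ into consecutive pieces of length $1/(\beta j)$, the last one possibly shorter. On the piece of index $k\ge0$ we have $2^{-\theta(u+v)j}\le2^{-k}2^{-\theta(t_I)j}$. Hence \eqref{eq:key} and \eqref{c:2} give
$$
\left|\int_Iw\,\psi(X+\xi)\,dX\right|\le C_2\left(\frac\Lambda\beta+\eta+2^{-\g j_0}\right)2^{-\theta(t_I)j},
$$
where $C_2$ depends only on $C_0$, $p$, $Q$. Choose $\eta$ and $\beta$ such that $C_2(\Lambda/\beta+\eta)\le1/4$. Then choose $j_0$ such that $C_22^{-\g j_0}\le1/4$ and the first condition in \eqref{imp:2} holds. For $j<j_0$ the left-hand side of \eqref{c:3} is $\lesssim2^{j_0}T$. So, if $T$ is small enough, \eqref{c:3} holds with a factor $1/2$ for all $j$, and \eqref{eq:standing} and \eqref{imp:2} are satisfied. This determines $T_0$, independently of $J$ and $x_*$.

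The set of $\tau\in[0,2T]$ such that $X$ is controlled on $D_\tau$ is a closed interval containing $0$. It is also relatively open. Indeed \eqref{imp:1} is strict, and a segment of $D_{\tau+d}$ lies in $D_\tau$ up to a piece of length at most $d$. This piece contributes at most $C_Jd$ to \eqref{c:2} and $C_Jd\,\|w\|_{L^\infty}$ to \eqref{c:3}, and only the indices $m\le J$ matter. Hence $X$ is controlled on all of $[0,T]^2$.

It remains to let $J\to\infty$. By Lemma \ref{l:transport},
$$
|X_v(u,v)-X_v(u',v)|\lesssim\inf_{m\ge0}\bigl(2^m|u-u'|+2^{-\g m}\bigr)\lesssim|u-u'|^{\g/2}.
$$
If $v_1-v_0>0$ is small, choose $j\ge j_0$ with $h\le v_1-v_0\le2h$. We use \eqref{st:V} at $v_1$ and at $v_0$, together with the regularity of the data, and find
$$
|X_v(u,v_1)-X_v(u,v_0)|\lesssim h^\veps+O^*(\delta)\lesssim|v_1-v_0|^\veps .
$$
The same bounds hold for $X_u$. So the approximate solutions are bounded in $C^{1,\veps}$, uniformly in $J$, and a subsequence converges in $C^1$. The functions $S_Ja$ converge uniformly, and \eqref{eq:X} is in divergence form. The limit therefore solves \eqref{eq:X} with the original $a$, and it satisfies \eqref{c:1}. This proves Proposition \ref{p:main}, and with it Theorems \ref{t:iso} and \ref{t:MA}. \qed

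\section{Proof of non-existence for $p=2$}\label{s:counter}

\subsection{The metric}

For $n\ge1$ choose radii with $\log(r_n^+/r_n^-)=2^n$, $r_1^+<1/2$ and $r_{n+1}^+\le r_n^-/8$. Let $\chi_n$ be a radial cut-off function, equal to $1$ on $\mc A_n=\{r_n^-\le|x|\le r_n^+\}$ and supported in $\{r_n^-/2\le|x|\le2r_n^+\}$, with $|D^k\chi_n|\le C_k|x|^{-k}$. Let $i(n)=1$ for odd $n$ and $i(n)=2$ for even $n$. We set
$$
q(x)=\frac{|x|^2}4+\frac13\sum_{n\ge1}2^{-n}\chi_n(x)\,|x|\,x_{i(n)},\qquad g=e^{2q}|dx|^2,\qquad f=-\Delta q .
$$
The second derivatives of the $n$-th term are $O(2^{-n})$, so $q\in C^2$. Its third derivatives are $O(2^{-n}/|x|)$, and their squared $L^2$ norm is $O(2^{-n})$. Hence $q\in W^{3,2}_{\rm loc}$. The function $q$ is smooth away from the origin, $\Delta q(0)=1$, and
\begin{equation}\label{eq:lapq}
\Delta q=1+2^{-n}\,\frac{x_{i(n)}}{|x|}\qquad\text{on }\mc A_n .
\end{equation}
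Thus $K=-e^{-2q}\Delta q$ and $f$ are negative near the origin, and $g$ and $f$ have the regularity stated in Theorem \ref{t:counter}.

Suppose that \eqref{eq:iso} or \eqref{eq:MA} has a $C^2$ solution near the origin. Let $\II$ be its second fundamental form or its Hessian. Then $\det\II=-\kappa^2$, with $\kappa^2=e^{2q}\Delta q$ or $\kappa^2=\Delta q$ respectively. The curls of the rows of $\II$ are continuous: they are given by \eqref{eq:GC} in the first case and vanish in the second.

\subsection{The asymptotic curve through the origin}

Choose vectors $e$, $e'$ with $\det(e,e')=1$, such that $e$ is a null vector of $\II(0)$ and $e'$ is not. In the coordinates $x=te+ye'$, write $\II=N\,dt^2+2M\,dt\,dy+L\,dy^2$. After changing the sign of $\II$ if necessary, $L>0$ near the origin. The slopes of the asymptotic directions are
$$
\lambda=\frac{\kappa-M}L,\qquad\mu=\frac{-\kappa-M}L .
$$
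We choose the sign of $\kappa$ so that $\lambda(0)=0$; then $\mu(0)\ne0$. The distributions $\ell_1=L_t-M_y$ and $\ell_2=M_t-N_y$ are continuous functions, and $N=\lambda\mu L$. Hence
\begin{equation}\label{eq:cons}
L_t+(\lambda L)_y=\ell_1+\kappa_y,\qquad(\mu L)_t+(\lambda\mu L)_y=-\ell_2-\kappa_t .
\end{equation}

By Peano's theorem there is a solution $y(t)$ of $\dot y=\lambda(t,y)$ with $y(0)=0$. We claim that, along this curve and for small $t>0$,
\begin{equation}\label{eq:mu}
\frac{d\mu}{dt}=-\frac{\kappa_t+\mu\kappa_y+\ell_2+\mu\ell_1}L .
\end{equation}
Fix $0<t_1<t_2$, and let $y_d$ be another solution, with $y_d(t_1)=y(t_1)+d$ and $d>0$ small. Put
$$
P(t)=\int_{y(t)}^{y_d(t)}L\,dy,\qquad R(t)=\int_{y(t)}^{y_d(t)}\mu L\,dy .
$$
The right-hand sides in \eqref{eq:cons} are continuous away from the origin, so Green's formula applies between the two curves. The fluxes through these curves vanish, and therefore
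$$
\dot P=\int_{y}^{y_d}(\ell_1+\kappa_y)\,dy,\qquad\dot R=-\int_{y}^{y_d}(\ell_2+\kappa_t)\,dy .
$$
In particular $|\dot P|\le CP$, so $y_d-y$ remains comparable to $d$ on $[t_1,t_2]$. As $d\to0$, the quotient $R/P$ converges uniformly to $\mu$, and its derivative converges uniformly to the right-hand side of \eqref{eq:mu}. This proves the claim.

The curve is $C^1$ and has the form $x(t)=t(e+o(1))$. For large $n$ it lies in $\mc A_n$ during an interval $\mc T_n$, and $\int_{\mc T_n}dt/t=2^n+o(1)$. Put $\Theta(x)=x/|x|$. By \eqref{eq:lapq} and homogeneity, on this interval
$$
\nabla\kappa(x(t))=\pm\frac{2^{-n}}{2t}\bigl(\nabla\Theta_{i(n)}(e)+o(1)\bigr)+O(1).
$$
Integrate \eqref{eq:mu} over $\mc T_n$, and set $e''=e+\mu(0)e'$. The increment of $\mu$ is
$$
\mp\frac1{2L(0)}\,\nabla\Theta_{i(n)}(e)\cdot e''+o(1).
$$
It must tend to $0$, because $\mu$ is continuous at the origin. Using both odd and even $n$, we get $D\Theta(e)\,e''=0$. This means that $e''$ is parallel to $e$, which contradicts $\mu(0)\ne0$. Theorem \ref{t:counter} is proved. \qed

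\begin{rem}
Theorem \ref{t:counter} shows that the exponent $p$ is optimal. We make no such claim for $\veps$ or for the logarithm in \eqref{h:LZ}. In particular, our results do not decide whether every negatively curved $C^{2,\alpha}$ metric, with $\alpha$ close to $1$, has a local $C^2$ isometric embedding. For such a metric the factor $m+1$ in \eqref{c:2} would become $2^{(1-\alpha)m}$, and the resonant term could no longer be absorbed by an exponent $\theta$ which decreases linearly.
\end{rem}

\end{document}
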